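# The KdV hierarchy on the half-line is well-posed in $H^{-1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Korteweg–de Vries equation on the right half-line is locally well-posed for initial data in $H^{-1}$ and Dirichlet data in $L^2$, and that the index $-1$ is optimal. The best previous index was $-3/4$. Well-posedness in $H^{-1}$ is also proved for Neumann and Robin conditions, and for every equation of the KdV hierarchy.

## 1. Results

Define differential polynomials without constant term by $G_0=u$ and $\partial_xG_{j+1}=(-\partial_x^3+4u\partial_x+2u_x)G_j$. Fix $j\ge1$ and put $m=2j+1$. We study real solutions of

$$u_t=\partial_xG_j(u)\quad(x>0),\qquad u(0,\cdot)=u_0,\qquad \Gamma u=h,\tag{1}$$

where $\Gamma u=\big(\mathfrak b(\partial_x)\partial_x^\ell u(\cdot,0)\big)_{0\le\ell<j}$. Here either $\mathfrak b(z)=1$ (Dirichlet) or $\mathfrak b(z)=z+\gamma$ with $\gamma\in\mathbb R$ (Robin, including Neumann). The case $j=1$ is KdV, $u_t+u_{xxx}=6uu_x$.

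**Previous results.** On the line, KdV is well-posed in $H^{-1}$ by Killip and Vişan [KV], and this is sharp by Molinet [M]. Well-posedness was extended to $j=2$ in [BKV] and to all $j$ in [KKL]. On the half-line the following was known.

- For KdV with Dirichlet data, well-posedness in $H^s(\mathbb R_+)$ was proved at $s=0$ by Colliander and Kenig [CK], and for $s>-3/4$ by Holmer [H] and Bona, Sun and Zhang [BSZ1]. Cavalcante [C] recently reached $s=-3/4$.
- For KdV with Robin data, Himonas and Yan [HY] reached $s>-3/4$.
- Bona, Sun and Zhang [BSZ2] reached $s>-1$ for Dirichlet data, but only in exponentially weighted spaces.
- For $j\ge2$ we know of no Sobolev well-posedness theorem for (1). The higher-order results [CaK, GK] concern nonlinearities with fewer derivatives.

The proofs of these half-line results are Picard iterations. Already on the line, iteration in $H^s$ fails for KdV when $s<-3/4$ [CCT], and for every $s$ when $j\ge2$ [P].

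Put
$$r_\ell=\frac{j-1-\ell}{m},\qquad \mathcal H(I)=\prod_{\ell=0}^{j-1}H^{r_{\ell+\deg\mathfrak b}}(I).$$
For KdV, $\mathcal H$ is $L^2$ in the Dirichlet case and $H^{-1/3}$ in the Robin case. Call $(u_0,h)$ *smooth* if $u_0\in C_c^\infty(0,\infty)$ and $h\in C_c^\infty(0,1)^j$. Since $|r_\ell|<1/2$ for $0\le \ell\le j$, smooth data are dense in $H^{-1}(\mathbb R_+)\times\mathcal H(0,1)$.

**Theorem 1.** *Let $\mathcal B$ be an open ball about $0$, of any radius, in $H^{-1}(\mathbb R_+)\times\mathcal H(0,1)$. There is $T>0$ with the following properties.*

1. *For smooth data in $\mathcal B$, problem (1) has a unique solution in $C^\infty([0,T];\mathcal S([0,\infty)))$.*
2. *The solution map extends uniquely to a continuous map $\mathcal B\to C([0,T];H^{-1}(\mathbb R_+))$.*
3. *For $0\le\ell\le j$ and every $L$, the derivative $\partial_x^\ell u$ lies in $C([0,L]_x;H^{r_\ell}(0,T))$ and depends continuously on the data in this norm. The extended solution satisfies the equation in distributions and attains its initial and boundary data.*

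**Theorem 2.** *Let $j=1$ and $s<-1$. There are smooth data $(u_0^n,0)$, bounded in $H^{-1}$ and tending to $0$ in $H^s(\mathbb R_+)$, whose solutions do not tend to $0$ in $C([0,T];H^s(\mathbb R_+))$, however small $T>0$ is.*

The notion of well-posedness is that of [KV]. We do not address unconditional uniqueness, global existence, or persistence of $H^s$ regularity for $-1<s<-3/4$.

**Method.** We write $u=v+w$, where $v$ is an exact *nonlinear* solution on the line. The correction $w$ is generated at the boundary and decays exponentially in $x$. It can therefore be found by iteration, although $v$ cannot.

To construct $w$ we use the idea of Gallego and Kwak [GK]. Lagrange interpolation at the rotated spectral points solves the boundary system and confines the Robin parameter to one scalar factor. We apply it on a shifted contour, where it gives a causal, exponentially decaying boundary operator with no Robin pole.

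That exponential weights turn dispersion into dissipation is due to Kato [K], and was used on the half-line in [BSZ2]. Our norms are modelled on the KdV–Burgers norms of [MR]; see [MV] for the $H^{-1}$ endpoint of that equation.

## 2. The equation on the line

A *form* is a multilinear expression
$$B(u_1,\dots,u_d)=\partial_x^{k_0}\prod_{i=1}^d\partial_x^{k_i}u_i,\qquad 2\le d\le j+1,\quad k_0\le1,\quad \sum_{i\ge1}k_i\le2j+2-2d .$$
By homogeneity the equation reads $u_t+Au=\mathcal N(u)$, where $A=(-1)^{j+1}\partial_x^m$ and $\mathcal N(u)$ is a linear combination of forms $B(u,\dots,u)$.

Extracting total derivatives until the highest derivative in each monomial occurs at least twice gives
$$G_j(u)=(-1)^j\partial_x^{2j}u+m(\partial_x^{j-1}u)^2+\sum_k\partial_x^kR_k(u).\tag{2}$$
Each monomial $\prod\partial_x^{k_i}u$ in $R_k$ has $k_i\le j-2$ and $\sum(k_i+\frac32)<m$. The coefficient $m$ is found by taking the quadratic part of $\int G_j=-\int x(4u\partial_x+2u_x)G_{j-1}$.

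If $u\in L^\infty_tH^{-1}\cap L^2_tH^{j-1}$ locally, interpolation and Sobolev embedding give $\partial_x^ku\in L^{m/(k+3/2)}_{\rm loc}$ for $k\le j-1$. So (2) defines a distribution. Interpolation also gives:

> $(*)$ If, locally, $u^n\to u$ in $L^\infty_tH^{-1}$ and $u^n$ is bounded in $L^2_tH^{j-1}$, then $R_k(u^n)\to R_k(u)$ in $L^1_{\rm loc}$.

The equation is invariant under $v_\lambda=\lambda^2v(\lambda^mt,\lambda x)$. For $0<\lambda\le1$,
$$\|v_\lambda(0)\|_{H^{-1}}^2=\lambda\int\frac{|\hat v_0|^2\,d\xi}{\lambda^{-2}+\xi^2}\le\lambda\|v_0\|_{H^{-1}}^2.\tag{3}$$

It is classical that Schwartz data on the line give global Schwartz solutions, and the conservation laws bound all their $H^k$ norms uniformly in time. Let $Q=(-2,2)^2$. We need three facts about Schwartz solutions whose data lie in a small ball of $H^{-1}(\mathbb R)$.

- **(W1)** $\sup_t\|v(t)\|_{H^{-1}}+\sup_{z\in\mathbb R^2}\|v\|_{L^2_tH^{j-1}_x(z+Q)}\lesssim\|v_0\|_{H^{-1}}$.
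- **(W2)** If $v_0^n$ converges in $H^{-1}$, then $v^n$ converges in $C([-T,T];H^{-1})$ for every $T$.
- **(W3)** In that case $v^n$ also converges in $L^2_tH^{j-1}_x(z+Q)$ for every $z$.

For $j=1$ these are in [KV, Theorems 1.1, 1.2 and §7]; the smoothing bound goes back to [BK]. For $j=2$ they are in [BKV, Theorems 1.1, 1.2 and §2].

For $j\ge3$ we use the preprint [KKL, Theorem 1.1]. It gives (W1) and (W2), and shows that the limit $v$ is a weak solution. It also gives, for a fixed $c$,
$$\|\operatorname{sech}(x-ct)\,\partial_x^{j-1}v\|_{L^2(\mathbb R^2)}\lesssim\|v_0\|_{H^{-1}}.\tag{4}$$

To deduce (W3), let the measure $\nu$ be a subsequential weak limit of $|\partial_x^{j-1}(v^n-v)|^2$. Then $(\partial_x^{j-1}v^n)^2\rightharpoonup(\partial_x^{j-1}v)^2+\nu$. Both $v^n$ and $v$ solve the equation, so (2) and $(*)$ give $\partial_x\nu=0$. Thus $\nu=\nu_0(dt)\,dx$. Applying (4) to $v^n_\lambda$ gives
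$$\iint\lambda^{-1}\operatorname{sech}^2(\lambda^{-1}x-c\lambda^{-m}t)\,|\partial_x^{j-1}v^n|^2\lesssim\int\frac{|\hat v_0^n|^2\,d\xi}{\lambda^{-2}+\xi^2}.$$
Let $n\to\infty$ and then $\lambda\to0$. We get $\nu_0(\mathbb R)=0$, which proves (W3).

## 3. Spaces and linear estimates

Fix $\varepsilon>0$ small, depending only on $j$. Put
$$b=\tfrac12-\varepsilon,\qquad q=\tfrac1{4\varepsilon},\qquad \mu=1+\frac{|\tau-\xi^m|}{\langle\xi\rangle^{2j}},\qquad\rho=\langle\xi\rangle+|\tau|^{1/m}.$$
Let $\|u\|_{X^{s,\beta}}=\|\langle\xi\rangle^s\mu^\beta\hat u\|_{L^2(\mathbb R^2)}$ and $X=X^{j-1,b}$. Define $S$ by
$$\|u\|_S=\|u\|_X+\|u\|_{C_b(\mathbb R_t;H^{-1})}+\sum_{\ell=0}^j\|\partial_x^\ell u\|_{C_b(\mathbb R_x;H^{r_\ell})}.$$
We have $\mu(\tau+\tau',\xi+\xi')\lesssim\mu(\tau,\xi)\langle(\tau',\xi')\rangle^{C}$. Hence multiplication by a $C_c^\infty$ function of $t$, of $x$, or of both is bounded on $X$ and on $S$, uniformly under translations.

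Let $\mathcal L=\partial_t+A+\Lambda$, and let $L_a=e^{ax}\mathcal Le^{-ax}$ for $1\le a\le4$. The symbol of $L_a$ is
$$\sigma_a=i(\tau-\xi^m)+p_a(\xi),\qquad p_a=\Lambda-i\big((\xi+ia)^m-\xi^m\big).$$
The leading term of $p_a$ is $ma\xi^{2j}$. Fix $\Lambda$ large. Then $\operatorname{Re}p_a\sim|p_a|\sim\langle\xi\rangle^{2j}$, and so $|\sigma_a|\sim\langle\xi\rangle^{2j}\mu$. Also $L_a^{-1}$ is *causal*: it preserves support in $\{t\ge0\}$.

Let $P_N$, $N=1,2,4,\dots$, be inhomogeneous Littlewood–Paley projections in $x$. For $f$ with frequency support in that of $P_N$, write
$$[f]=N^j\|\mu^b\hat f\|_2\sim N\|f\|_X .$$

**Lemma 3.** *For such $f$:*

- (a) $\|f\|_{L^4_xL^\infty_t}\lesssim N^{j+1/4}\|\mu^{1-b}\hat f\|_2$;
- (b) $\|f\|_{L^p_xL^2_t}\lesssim N^{-j}[f]$ *for* $2\le p\le8$;
- (c) $\|f\|_{L^4_xL^r_t}\lesssim N^{1/4-(2j+1/2)/r}[f]$ *for* $2\le r\le q$;
- (d) $\|f\|_{L^\infty_xL^q_t}\lesssim N^{1/2}[f]$.

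*Proof.* For dyadic $R$, let $f_R$ be the part of $f$ where $\mu\sim R$. We use the maximal estimate $\|e^{-tA}\phi\|_{L^4_xL^\infty_t}\lesssim\|\phi\|_{\dot H^{1/4}}$ of [KPV]. Writing $f_R$ as a superposition of modulated free waves gives
$$\|f_R\|_{L^4_xL^\infty_t}\lesssim N^{1/4}(N^{2j}R)^{1/2}\|f_R\|_2 .$$
For fixed $\tau$, the $\xi$-support of $\hat f_R$ has measure $O(R)$. The Plancherel, Minkowski and Hausdorff–Young inequalities then give
$$\|f_R\|_{L^p_xL^2_t}\lesssim R^{1/2-1/p}\|f_R\|_2 .$$
Summing in $R$ proves (a) and (b). Interpolating the two bounds with $p=4$ produces the factor $R^{1/2-1/(2r)}\le R^{b-\varepsilon}$, which proves (c). Bernstein's inequality gives (d). ∎

For $N\ge2$, let $T_N$ be a smooth cutoff to $|\tau|\le cN^m$, with $c$ so small that $|\tau|\le|\xi|^m/2$ on the support of $T_NP_N$. Put
$$\|u\|_*=\|u\|_X+\|u\|_{L^\infty_tH^{-1}}+\|\rho^{j-1}\hat u\|_{L^2_\tau L^1_\xi},\qquad e_N(u)=N^j\|T_NP_Nu\|_{L^\infty_xH^{-1/m}_t}.$$
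The inequality $|\xi|^\ell\langle\tau\rangle^{r_\ell}\lesssim\rho^{j-1}$ holds everywhere if $\ell<j$. For $\ell=j$ it holds where $\langle\tau\rangle\gtrsim|\xi|^m$. Hence, for Schwartz $u$,
$$\|u\|_S\lesssim\|u\|_*+\sum_{N\ge2}e_N(u).\tag{5}$$
On the support of $T_NP_N$ we have $|\partial_\tau^k\partial_\xi^l\sigma_a^{-1}|\lesssim N^{-m-mk-l}$. So $L_a^{-1}$ acts there by a kernel of $L^1$ norm $O(N^{-m})$, and
$$e_N(L_a^{-1}F)\lesssim N^{-m}e_N(F).\tag{6}$$

**Lemma 4.** *We have $\|u\|_*\lesssim\|u\|_{X^{j-1,1-b}}$. If $f$ has frequency $N$, then $\|\rho^{j-1}\hat f\|_{L^2_\tau L^1_\xi}\lesssim N^\varepsilon\|f\|_X$.*

*Proof.* The $L^\infty_tH^{-1}$ bound follows from $\int\mu^{-2(1-b)}d\tau\lesssim\langle\xi\rangle^{2j}$. For the other bounds, Cauchy–Schwarz reduces us to estimating
$$I_N=\int_{\langle\xi\rangle\sim N}(\rho/N)^{2j-2}\mu^{-2\beta}\,d\xi,\qquad\beta\in\{b,1-b\}.$$
Let $k$ be the real $m$th root of $\tau$. If $|k|\lesssim N$, then $\rho\sim N$ and $\mu\sim\langle\xi-k\rangle$. If $|k|\gg N$, then
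$$I_N\lesssim N^{1-2\beta}(N/|k|)^{2\beta m-2j+2}\le N^{1-2\beta}.$$
Thus, uniformly in $\tau$, we have $I_N\lesssim N^{2\varepsilon}$ for $\beta=b$ and $\sum_NI_N\lesssim1$ for $\beta=1-b$. ∎

## 4. The endpoint multilinear estimate

**Proposition 5.** *For every form $B$, Schwartz functions $u_i$ and $1\le a\le4$, the function $U=L_a^{-1}B(u_1,\dots,u_d)$ satisfies*
$$\|U\|_*+\sup_NN^{1/20}e_N(U)\lesssim\prod_i\|u_i\|_X .$$
*Hence $L_a^{-1}B$ extends to a bounded multilinear map $X^d\to S$.*

*Proof.* Normalize $\|u_i\|_X=1$. Decompose $B$ into pieces $F=P_NB(P_{N_1}u_1,\dots,P_{N_d}u_d)$. We may assume $M:=N_1\ge\dots\ge N_d$, so that $N\lesssim M$. Put $c_i=\|P_{N_i}u_i\|_X$ and $\tilde P_N=N^{-1}\partial_x^{k_0}P_N$. Then
$$F=NM^{2j+2-2d}N_1\cdots N_d\,\tilde P_N(f_1\cdots f_d),\qquad[f_i]\lesssim c_i,\tag{7}$$
where $f_i$ has frequency $N_i$. Call the piece *exceptional* if $d=2$, $M$ exceeds a large constant, and $N\le M^{9/10}$.

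We use the resonance relation for odd $m$. If $\xi_0+\xi_1+\xi_2=0$, then
$$|\xi_0^m+\xi_1^m+\xi_2^m|\sim\min|\xi_i|\,\max|\xi_i|^{2j}.\tag{8}$$

**Step 1: non-exceptional pieces.** We show $\|F\|_{X^{-j-1,-b}}\lesssim M^{-1/6}$. This bound is summable over all pieces. It controls $\|L_a^{-1}F\|_*$ by Lemma 4.

By duality it suffices to bound
$$J=M^{2j+2-2d}N_1\cdots N_d\Big|\iint f_0f_1\cdots f_d\Big|,$$
where $f_0$ has frequency $N_0=N$ and $[f_0]\lesssim1$. At least two of the $d+1$ frequencies are comparable to $M$.

Fix any index $\alpha$ and put $f_\alpha$ in $L^2_{t,x}$. Put another factor, of frequency comparable to $M$, in $L^4_xL^r_t$ with $\frac1r=\frac12-\frac{d-1}q$. Put a third factor in $L^4_xL^q_t$ and the rest in $L^\infty_xL^q_t$. Lemma 3 gives
$$\Big|\iint f_0\cdots f_d\Big|\lesssim\|f_\alpha\|_2\,M^{-j+\frac14+\frac{d-2}2+C\varepsilon}.\tag{9}$$

If $d\ge3$, choose $N_\alpha\sim M$. Then $J\lesssim M^{5/4-d/2+C\varepsilon}\le M^{-1/4+C\varepsilon}$.

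If $d=2$, let $K=\min(N,N_2)$. By (8) we may restrict one factor $f_\alpha$ to the region $N_\alpha^{2j}\mu\gtrsim M^{2j}K$. (When $K=1$ this is automatic for a factor of top frequency.) Then $\|f_\alpha\|_2\lesssim M^{-j+C\varepsilon}K^{-1/2}$, and (9) gives
$$J\lesssim N_2K^{-1/2}M^{-3/4+C\varepsilon}.$$
Either $K=N_2$ or $K\gtrsim M^{9/10}$. In both cases $J\lesssim M^{-1/5+C\varepsilon}$.

**Step 2: exceptional pieces.** Here $N_2\sim M$, and $\sum_{N_1\sim N_2}c_1c_2\lesssim1$. Split $f_i=f_i^{\rm lo}+f_i^{\rm hi}$, where $f_i^{\rm lo}$ is the part with $\mu<c_*N$ and $c_*$ is a small constant. Write $F=F'+F''$, where $F''$ is the contribution of $f_1^{\rm lo}f_2^{\rm lo}$.

In $F'$, put a high-modulation factor in $L^2$ and the other factor in $L^4_xL^2_t$. This gives
$$\|F'\|_{L^{4/3}_xL^1_t}\lesssim N^{1-b}c_1c_2 .$$
The dual of Lemma 3(a) yields $\|L_a^{-1}F'\|_X\lesssim N^{-1/4+\varepsilon}c_1c_2$. Lemma 4 bounds the $L^2_\tau L^1_\xi$ term with a further factor $N^\varepsilon$.

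Next let $\phi(x)$ have frequency comparable to $N$. Then
$$\langle L_a^{-1}F'(t_0),\phi\rangle=\int_{t<t_0}\langle F'(t),z(t)\rangle\,dt,$$
where $z(t)$ has spatial Fourier transform $e^{i(t-t_0)\xi^m-|t-t_0|\bar p_a}\hat\phi$. Its space-time transform is $O(N^{-2j}\mu^{-2}|\hat\phi|)$. So Lemma 3(a) gives $\|z\|_{L^4_xL^\infty_t}\lesssim N^{-3/4}\|\phi\|_{H^1}$. Altogether
$$\|L_a^{-1}F'\|_*\lesssim N^{-1/4+2\varepsilon}c_1c_2,$$
which is summable.

Now let $H=L_a^{-1}F''$ and $\Theta=M^{2j}N$. By (8), $|\tau|\sim|\sigma_a|\sim\Theta$ on the support of $\hat H$. Thus $|\hat H|\lesssim|\widehat{f_1^{\rm lo}f_2^{\rm lo}}|$ there, and Lemma 3(b) gives
$$\|H\|_2\lesssim\Theta^{1/2}\|f_1^{\rm lo}f_2^{\rm lo}\|_{L^2_xL^1_t}\lesssim N\Theta^{-1/2}.$$
Consequently
$$\|H\|_X\lesssim(\Theta/N^{2j})^{-\varepsilon}\le M^{-\varepsilon/5},\qquad\|\rho^{j-1}\hat H\|_{L^2_\tau L^1_\xi}\lesssim(N\Theta^{-1/m})^{3/2}\le M^{-1/10}.$$
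Finally let $g_i(\xi)=\int|\hat f_i^{\rm lo}|\,d\tau$. Cauchy–Schwarz gives $\|g_i\|_2\lesssim N^\varepsilon c_i$. Therefore
$$\|H\|_{L^\infty_tH^{-1}}\lesssim N^{-1/2}\|g_1*g_2\|_\infty\lesssim N^{-1/2+2\varepsilon}c_1c_2 .$$
All three bounds are summable.

**Step 3: the quantities $e_N$.** Consider any piece (7), and let $f=f_1f_3\cdots f_d$. Lemma 3(c),(d) give $\|f\|_{L^4_xL^2_t}\lesssim M^{-j+(d-2)(1/2+C\varepsilon)}c_1$. By (6), the contribution of the piece to $e_N(U)$ is at most a constant times
$$N^{-j}M^{j-1-(d-2)/3}N_2\,c_1\sup_{\|g\|_{L^4_xL^2_t}\le1}\|T_N\tilde P_N(gf_2)\|_{L^\infty_xH^{-1/m}_t}.$$

If $M\sim N$, put $f_2$ in $L^4_xL^m_t$. Then $gf_2\in L^2_xL^p_t$ with $\frac1p=\frac12+\frac1m$, and $L^p\subset H^{-1/m}$. Bernstein's inequality in $x$ costs $N^{1/2}$. The contribution is
$$O\big(N^{-1/2}N_2^{1/4+1/(2m)}\big)=O(N^{-1/12}),$$
and there are $O(\log^dN)$ such pieces.

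If $M\gg N$, then $N_2\sim M$. Put $f_2$ in $L^8_xL^2_t$, so that $gf_2\in L^{8/3}_xL^1_t$. Bernstein's inequality costs $N^{3/8}$, and $T_N:L^1\to H^{-1/m}$ has norm $O(N^{j-1/2})$. The contribution is $O(N^{-1/8}M^{-(d-2)/3}c_1c_2)$. These terms sum to $O(N^{-1/8})$.

The last assertion of the proposition follows from (5). ∎

We now localize. Choose $\eta\in C_c^\infty(-1,1)$ whose integer translates $\eta_n(x)$ sum to $1$. For $a\in\mathbb R$ put
$$\|u\|_{X_a}=\sup_ne^{an}\|\eta_nu\|_X,\qquad\|u\|_{S_a}=\sup_ne^{an}\|\eta_nu\|_S .$$
For Schwartz $F$ with compact support in $x$, let $DF=e^{-ax}L_a^{-1}e^{ax}F$. Shifting the $\xi$-contour shows that this does not depend on $a\in[1,4]$. The operator $D$ is a causal right inverse of $\mathcal L$.

Let $\tilde\eta_n$ be translates of a cutoff equal to $1$ near $\operatorname{supp}\eta$. Define $DB=\sum_nDB_n$, where $B_n=B(\eta_nu_1,\tilde\eta_nu_2,\dots,\tilde\eta_nu_d)$.

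**Corollary 6.** *If $a=a_1+\dots+a_d\in[2,3]$, then $\|DB(u_1,\dots,u_d)\|_{S_a}\lesssim\prod\|u_i\|_{X_{a_i}}$.*

*Proof.* Let $a'\in\{1,4\}$. By the Leibniz rule, $e^{a'(x-n)}B_n$ is a combination of forms with first argument $e^{a'(x-n)}\eta_nu_1$. Proposition 5 gives
$$e^{ak}\|\eta_kDB_n\|_S\lesssim e^{(a-a')(k-n)}\prod\|u_i\|_{X_{a_i}}.$$
Take $a'=4$ for $k\ge n$ and $a'=1$ for $k<n$. The exponential factor is then at most $e^{-|k-n|}$, and we sum in $n$. ∎

## 5. The boundary operator

**Proposition 7.** *Let $|\gamma|\le1$ and let $\Lambda$ be large. There is a bounded operator $\mathcal P:\mathcal H(\mathbb R)\to S_4$ such that $\mathcal L\mathcal Pg=0$ for $x>0$ and $\Gamma\mathcal Pg=g$. It is causal, preserves real-valuedness, and commutes with time translations.*

*Proof.* Let $\kappa=(\Lambda+i\tau)^{1/m}$ be the principal root. For $1\le n\le j$ put $\omega_n=e^{i\pi(2n-j-1)/m}$. Since $\omega_n^m=(-1)^{j+1}$, the function $e^{i\tau t-\kappa\omega_nx}$ is annihilated by $\mathcal L$. For $\operatorname{Im}\tau\le0$ we have $|\arg(\kappa\omega_n)|\le\frac\pi2-\frac\pi m$. So for large $\Lambda$,
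$$\operatorname{Re}(\kappa\omega_n)-4\sim|\kappa|,\qquad|\mathfrak b(-\kappa\omega_n)|\sim|\kappa|^{\deg\mathfrak b}.$$

Following [GK], introduce the Lagrange basis at the rotated points:
$$\prod_{k\ne n}\frac{z-\omega_k}{\omega_n-\omega_k}=\sum_{\ell=0}^{j-1}l_{n\ell}z^\ell .$$
Interpolating $z^k$ gives $\sum_n\omega_n^kl_{n\ell}=\delta_{k\ell}$ for $0\le k<j$. For $x\ge0$, define the time Fourier transform of $\mathcal Pg$ to be
$$\sum_{n=1}^jC_n(\tau)e^{-\kappa\omega_nx},\qquad C_n=\frac1{\mathfrak b(-\kappa\omega_n)}\sum_{\ell=0}^{j-1}l_{n\ell}(-\kappa)^{-\ell}\hat g_\ell .$$
Applying $\mathfrak b(\partial_x)\partial_x^k$ cancels the scalar factor, and the interpolation identity gives $\Gamma\mathcal Pg=g$. Moreover $\||\kappa|^{j-1}C_n\|_2\lesssim\|g\|_{\mathcal H}$.

We extend to $x<0$ by a rational symbol, as in [C]. Put $\beta=\kappa\omega_n-4$ and $K=j+2$. Extend $e^{-\beta x}$ by the function whose Fourier transform, up to normalization, is
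$$E(\tau,\xi)=\frac1{\beta+i\xi}\left(\frac{-4i\xi\beta}{(\beta-i\xi)^2}\right)^{K}.$$
The bracket equals $1$ at $\xi=i\beta$, the only pole of $E$ in the upper half-plane. So this is indeed an extension. It satisfies
$$|E|\lesssim|\kappa|^{-1}\varpi^K,\qquad\varpi=\min(|\xi|/|\kappa|,\,|\kappa|/|\xi|).$$

Thus $e^{4x}\mathcal Pg$ is a sum of functions $W$ with $\hat W=C_nE$. It suffices to bound $\|W\|_S$ by $\||\kappa|^{j-1}C_n\|_2$.

Since $\langle\xi\rangle^{j-1}\mu^b\lesssim\langle\xi\rangle^{-1}\rho^{m/2}$, the $X$ bound and the trace bounds follow from
$$\int\langle\xi\rangle^{-2}\rho^m|E|^2d\xi\lesssim|\kappa|^{2j-2},\qquad\int|\xi|^\ell|E|\,d\xi\lesssim|\kappa|^\ell\quad(\ell\le j).$$
Next, $\int|\kappa|^{-2j}\varpi^{2K-1}d\tau\lesssim|\xi|$. Cauchy–Schwarz therefore gives
$$\int\langle\xi\rangle^{-2}\Big(\int|\hat W|\,d\tau\Big)^2d\xi\lesssim\iint|\kappa|^{2j-2}|C_n|^2\,\varpi\,\frac{d\xi}{|\xi|}\,d\tau\lesssim\||\kappa|^{j-1}C_n\|_2^2 .$$
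This is the $C_tH^{-1}$ bound. Continuity in $t$ and in $x$ follows by dominated convergence.

All multipliers are analytic and polynomially bounded in $\operatorname{Im}\tau<0$, so $\mathcal P$ is causal by Paley–Wiener. It preserves real-valuedness because conjugation permutes the $\omega_n$. ∎

## 6. Whole-line solutions belong locally to $S$

Fix $\chi\in C_c^\infty(Q)$ equal to $1$ on $[-1,1]^2$. Write $\chi^z$ for its translate by $z\in\mathbb R^2$.

**Proposition 8.** *Let $\delta$ be small. Schwartz solutions on the line with $\|v_0\|_{H^{-1}}\le\delta$ satisfy $\sup_z\|\chi^zv\|_S\lesssim\delta$. If such data $v_0^n$ converge in $H^{-1}$, then $\chi^zv^n$ converges in $S$ for every $z$.*

*Proof.* Put $\|v\|_{\rm ul}=\sup_z\|\chi^zv\|_X$. Let $v,v'$ be two such solutions and $f=v-v'$. For $\zeta\in C_c^\infty(z+Q)$,
$$L_1(\zeta f)=\zeta\big(\mathcal N(v)-\mathcal N(v')\big)+\sum_{k\le2j}\partial_x^k(\zeta_kf),$$
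where the $\zeta_k$ are linear combinations of $\zeta$ and its derivatives. Set
$$E_z=\|f\|_{L^2_tH^{j-1}_x(z+Q)},\qquad Z_z=\sum_{d=2}^{j+1}\big(\|v\|_{\rm ul}+\|v'\|_{\rm ul}\big)^{d-1}\sup_{|z'-z|\le C}\|\chi^{z'}f\|_X .$$

By the Leibniz rule, the nonlinear term is a combination of forms in localized functions, so Proposition 5 applies to it. The remaining sum is $O(E_z)$ in $X^{-j-1,0}$. Lemma 4 and (6) give
$$\|\zeta f\|_*\lesssim E_z+Z_z,\qquad e_N(\zeta f)\lesssim N^{-1/20}Z_z+N^{-1}\sum_ke_N(\zeta_kf).$$
Apply the second inequality once more, to each $\zeta_k$. Then use Bernstein's bound $e_N(g)\lesssim N^{3/2}\|g\|_{L^2H^{j-1}}$. The result is $e_N(\zeta f)\lesssim N^{-1/20}Z_z+N^{-1/2}E_z$. By (5),
$$\|\chi^zf\|_S\lesssim E_z+Z_z\quad\text{uniformly in }z.\tag{10}$$

Take $v'=0$ and apply (10) to $v_\lambda$. By (3) and (W1),
$$\|v_\lambda\|_{\rm ul}\lesssim\delta+\sum_{d=2}^{j+1}\|v_\lambda\|_{\rm ul}^d\qquad(0<\lambda\le1).$$
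All derivatives of $v$ are bounded on $\mathbb R^2$. So $\|v_\lambda\|_{\rm ul}$ is continuous in $\lambda$ and tends to $0$ with $\lambda$. A continuity argument gives $\|v\|_{\rm ul}\lesssim\delta$, and (10) proves the first claim.

For two solutions, multiply (10) by $e^{-|z|}$, take the supremum, and absorb the $Z_z$ term. This gives
$$\sup_ze^{-|z|}\|\chi^zf\|_S\lesssim\sup_ze^{-|z|}E_z .$$
For $f=v^n-v^{n'}$ the right side tends to $0$ by (W1) and (W3). ∎

## 7. Proof of Theorem 1

Fix $\psi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Fix a smooth $\vartheta(x)$ equal to $0$ for $x\le-1$ and to $1$ for $x\ge-1/2$.

**Reduction to small data.** Odd extension is bounded from $H^{-1}(\mathbb R_+)$ to $H^{-1}(\mathbb R)$. Since $|r_\ell|<1/2$, extension by zero and multiplication by $\mathbf 1_{t>0}$ are bounded on $\mathcal H$.

Scaling replaces $\gamma$ by $\lambda\gamma$ and $h_\ell$ by $\lambda^{2+\ell+\deg\mathfrak b}h_\ell(\lambda^mt)$. After multiplication by $\psi$, the new boundary data have norm $O(\lambda^{1/2}\|h\|_{\mathcal H})$. For an exponent $r\ge0$ this follows from $\|\psi f\|_{H^r}\lesssim\|f\|_{\dot H^r}$. For $r<0$ it follows from $\langle\lambda^m\tau\rangle\ge\lambda^m\langle\tau\rangle$.

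By (3), it therefore suffices to work on $0\le t\le1$, with $|\gamma|\le1$, in the following setting:

- $u_0$ is the restriction of some $v_0\in C_c^\infty(\mathbb R\setminus\{0\})$;
- $h\in C_c^\infty(0,2)^j$;
- $\|v_0\|_{H^{-1}}+\|h\|_{\mathcal H(\mathbb R)}\le\delta$, with $\delta$ small.

The original lifespan is then $T=\lambda^m$.

**Construction.** Let $v$ be the solution on the line with data $v_0$. Put
$$V=\psi(t)\vartheta(x)v,\qquad\theta=\psi(t)e^{\Lambda t},\qquad g=e^{-\Lambda t}\big(h-\mathbf 1_{t>0}\Gamma V\big).$$
By Proposition 8, $\|V\|_{S_0}+\|g\|_{\mathcal H}\lesssim\delta$.

Expand $\mathcal N(v+w)-\mathcal N(v)$ as a combination of forms $B(w,f_2,\dots,f_d)$ with $f_i\in\{v,w\}$. Let $F(y)$ be the same combination with $y$ in the first slot, and with $V,\theta y$ replacing $v,w$ in the other slots. We solve
$$y=\vartheta\,\big[DF(y)+\mathcal P\big(g-\Gamma DF(y)\big)\big]\tag{11}$$
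among functions in $S_3$ supported in $\{x\ge-1\}$.

For such functions, $\|y\|_{S_0}\lesssim\|y\|_{S_2}\lesssim\|y\|_{S_3}$. By Corollary 6 and Proposition 7, the right side of (11) maps a ball of radius $C\delta$ into itself, with Lipschitz constant $O(\delta)$. The fixed point satisfies
$$\|y\|_{S_3}\lesssim\|g\|_{\mathcal H}.\tag{12}$$
By causality, all iterates starting from $0$ are supported in $\{t\ge0\}$. Hence so is $y$, and $y(0)=0$. Therefore
$$u=v+e^{\Lambda t}y$$
solves (1) for $0\le t\le1$, with the forms understood by continuous extension.

**Smoothness.** Since $v_0$ vanishes near $0$, the equation shows that all derivatives of $v$ vanish at $(0,0)$. Hence $g\in C_c^\infty(\mathbb R)^j$.

The time translate $y(\cdot+t_0)$ solves (11) with $V,\theta,g$ translated, and these depend smoothly on $t_0$. The implicit function theorem gives $\partial_t^ky\in S_3$ for all $k$. So for $n\ge0$, the function $y$ is smooth in $t$ with values in $H^{j-1}(n,n+2)$, with norms $O(e^{-3n})$.

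Let $s\ge j-1$ be an integer. On a bounded interval, every form is bounded from $(H^s)^d$ to $H^{s+1-m}$. This is clear if $s>2j-2$. Otherwise at most one factor carries more than $s$ derivatives. Move the excess, at most $2j-2-s$ derivatives, outside by the Leibniz rule. The remaining products lie in $L^1\subset H^{-1}$.

Mollifying in $x$ shows that $F(y)$ is given by these ordinary products. The equation $\mathcal Ly=F(y)$ then gains one $x$-derivative at a time. The bounds $O(e^{-3n})$ persist, because each term of $F(y)$ contains $y$. Thus $u\in C^\infty([0,1];\mathcal S([0,\infty)))$.

**Uniqueness of smooth solutions.** Let $f$ be the difference of two such solutions, and let $p=\mathfrak b(\partial_x)f$. Then $\partial_x^\ell p(t,0)=0$ for $\ell<j$, and
$$p_t+Ap=\sum_{k\le2j-1}\alpha_k\partial_x^kp+\alpha f,$$
with coefficients that are Schwartz in $x$, uniformly in $t$.

Fix a nonzero $\zeta\ge0$ in $C_c^\infty(0,1)$ and put $I=\int\zeta f\,dx$. Solving $\mathfrak b(\partial_x)f=p$ gives
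$$\|(1+x)^{-2}f\|_2\lesssim\|p\|_2+|I|.$$
In the Robin case, one integrates from $+\infty$ if $\gamma<0$, and otherwise uses $I$ to determine the constant of integration. The equation for $f$ gives $|I'|\lesssim\|f\|_{L^2(0,1)}$.

Multiply the equation for $p$ by $(1+x)p$ and integrate by parts:
$$\frac12\frac d{dt}\int(1+x)p^2+\frac m2\|\partial_x^jp\|_2^2+\frac12|\partial_x^jp(t,0)|^2\le C\|p\|_{H^{j-1}}\|p\|_{H^j}+CI^2 .$$
The right side is at most $\|\partial_x^jp\|_2^2+C'(\|p\|_2^2+I^2)$. Grönwall's inequality for $\int(1+x)p^2+I^2$ gives $f=0$. This proves part 1.

**Continuity.** Let $y,y'$ correspond to two sets of data, and subtract the equations (11). Every term containing $V-V'$ also contains a factor $y$ or $y'$, which is $O(\delta)$ in $X_3$. Corollary 6 gives
$$\|y-y'\|_{S_2}\lesssim\|g-g'\|_{\mathcal H}+\delta\|V-V'\|_{X_{-1}}+\delta\|y-y'\|_{S_2},$$
and the last term can be absorbed.

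Take a Cauchy sequence of smooth data. By Proposition 8, $V^n$ is bounded in $S_0$ and each $\eta_kV^n$ converges in $S$. Since $V^n$ is supported in $\{x\ge-1\}$, it converges in $S_{-1}$. Hence $g^n$ converges in $\mathcal H$ and $y^n$ converges in $S_2$.

Together with (W2) and Proposition 8, this shows that $u^n$ converges in all the norms of parts 2 and 3. The solution map thus sends Cauchy sequences to Cauchy sequences, and so has a unique continuous extension.

The initial and boundary conditions pass to the limit in these norms. The norms also control $L^2_tH^{j-1}(0,L)$, so the equation passes to the limit by (2) and $(*)$. ∎

## 8. Proof of Theorem 2

We adapt Molinet's Miura map argument [M], and then translate the example away from the boundary. By scaling, assume $|\gamma|\le1$.

Recall that if $p$ solves the Gardner equation $p_t+p_{xxx}=\partial_x(6p^2+2p^3)$, then $\mathcal M(p)=p_x+2p+p^2$ solves KdV. Schwartz solutions of the Gardner equation are global and conserve the $L^2$ norm.

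Take a small nonzero $\phi\in C_c^\infty(\mathbb R)$. Let $p_*$ solve the ODE $\mathcal M(p_*)=-\phi^2/2$ and vanish to the left of $\operatorname{supp}\phi$. Then $p_*$ is a nonzero Schwartz function.

Let $p^n$ be the Gardner solution with data $p_*+\phi\cos nx$, and let $v^n=\mathcal M(p^n)$. Its initial value is
$$v_0^n=(\phi\cos nx)'+2(1+p_*)\phi\cos nx+\tfrac12\phi^2\cos2nx .$$
This lies in $C_c^\infty$, has $H^{-1}$ norm at most $\delta$, and tends to $0$ in $H^s$.

We claim that $v^n\not\to0$ in distributions on $(0,T)\times\mathbb R$. By (W1), $v^n$ is bounded in $L^2_{\rm loc}$. The identity $p^n_x=v^n-2p^n-(p^n)^2$ then bounds $p^n$, first in $L^2_tL^\infty_{\rm loc}$ and then in $L^2_tH^1_{\rm loc}$. The Gardner equation bounds $p^n_t$ in $L^2_tH^{-3}_{\rm loc}$.

By the Aubin–Lions lemma, a subsequence converges in $L^2_{\rm loc}$ and in $C_tH^{-1}_{\rm loc}$ to some $p\in L^\infty_tL^2$ with $p(0)=p_*$. If $v^n\to0$, then $\mathcal M(p(t))=0$ for almost every $t\in(0,T)$. The only $L^2$ solution of this ODE is $0$. This contradicts $p(0)=p_*\neq0$ and proves the claim.

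Now apply the construction of §7 with $v_0=v_0^n(\cdot-R_n)$ and $h=0$. Since $v^n$ is Schwartz, we can choose $R_n\to\infty$ so that $v_0$ is supported in $\mathbb R_+$ and $\|g\|_{\mathcal H}\le1/n$. By (12), the half-line solutions satisfy
$$u^n-v^n(\cdot,\cdot-R_n)\to0\quad\text{in }C([0,1];H^{-1}(\mathbb R_+)).$$
Their data tend to $0$ in $H^s(\mathbb R_+)$. If $u^n\to0$ in $C([0,T];H^s(\mathbb R_+))$, then pairing with test functions translated by $R_n$ would give $v^n\to0$ in distributions. This contradicts the claim. ∎
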